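\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Hyp}{Hyp}
\DeclareMathOperator{\PGO}{PGO}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Par}{Par}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\mm}{\mathfrak{m}}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{notation}[equation]{Notation}

\begin{document}
\title[$R$-Triviality and Retract Rationality]
{$R$-Triviality and Retract Rationality for Reductive Groups over an Arbitrary Field}
\author{Claude}
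\date{Autonomous unpublished manuscript}

\begin{abstract}
Two results are established. (1) If $G$ is an isotrivial reductive group scheme over a noetherian local ring $A$ with infinite residue field $K$, then every $R$-trivial element of $G(K)$ lifts to an $R$-trivial element of $G(A)$. (2) A connected reductive group over an arbitrary field is retract rational if and only if it is $R$-trivial. The second statement was known for tori and for isotropic simply connected groups.
\end{abstract}

\maketitle

\section{Introduction}

\noindent
A variety over a field $k$ is \emph{retract rational}, in the sense of Saltman \cite{Sa}, if some dense open subset of it is a retract of an open subset of an affine space. A connected reductive $k$-group $G$ with this property is \emph{$R$-trivial}: over every extension $E$ of $k$, every point of $G(E)$ can be joined to the identity by a rational curve. The problem treated here is whether the converse holds. In practice it is $R$-triviality that one can verify, by computing with quadratic forms or algebras, whereas retract rationality is what one needs in order to lift or approximate rational points.

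All reductive groups and group schemes below have connected fibers. For a local ring $A$, let $A[t]_\Sigma$ be the localization of $A[t]$ at the polynomials whose values at $0$ and $1$ are units. For an $A$-group scheme $G$ we put, as in \cite{GS},
\[
RG(A)=\{f(1)\mid f\in G(A[t]_\Sigma),\ f(0)=1\}.
\]
This is a normal subgroup of $G(A)$. Its elements are called $R$-trivial, and the quotient is written $G(A)/R$. Over a field this is Manin's group of $R$-equivalence classes. A reductive group scheme is \emph{isotrivial} if it is split by a finite \'etale cover of the base. This is automatic if it is defined over a subfield of $A$, or if $A$ is henselian.

The following lifting theorem leads to a positive solution of the problem.

\begin{theorem}\label{thm:lift}
Let $A$ be a noetherian local ring with infinite residue field $K$, and let $G$ be an isotrivial reductive group scheme over $A$. Then $RG(A)\to RG(K)$ is surjective.
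\end{theorem}

\begin{theorem}\label{thm:main}
For a reductive group $G$ over an arbitrary field $k$, the following are equivalent:
\begin{enumerate}
\item $G$ is retract rational over $k$;
\item $G(E)/R=1$ for every field extension $E/k$;
\item the generic point of $G$ lies in $RG(k(G))$.
\end{enumerate}
\end{theorem}

The proof has a parallel in work of Parimala, Tignol and Weiss \cite{PTW}. By a theorem of Merkurjev \cite{Me}, the multipliers of the $R$-trivial similitudes of a quadratic form $q$ make up the group $\Hyp(q)$, which is generated by squares and by norms from the finite extensions over which $q$ is hyperbolic. For certain forms of dimension $8$ and $12$, it is shown in \cite{PTW} that these extensions can be replaced by a family of quadratic extensions parametrized by a vector space. Norms from such a family can be lifted along with the parameters. We make a replacement of this kind for every reductive group. The condition that $q$ be hyperbolic becomes the existence of a cocharacter of a given type, the quadratic extensions become complete intersections in a flag variety, and the norm becomes the value of a rational curve with prescribed poles. A complete intersection through a given point contains unwanted further points. We cancel them by creating the poles in pairs.

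In \S\ref{sec:cochar} we assemble the facts we need about cocharacters and construct the complete intersections. In \S\ref{sec:curves} we construct the rational curves and prove both theorems. In \S\ref{sec:appl} we deduce, for all reductive groups, that $R$-equivalence is the only obstruction to weak approximation, that $G(A)/R$ depends only on the closed fiber when $A$ is henselian, and that retract rationality specializes. In \S\ref{sec:inj} we show that a map from a smooth variety to $G$ which is generically $R$-trivial is $R$-trivial on every local ring.

For background on $R$-equivalence in algebraic groups we refer to \cite{Gi09}. Theorem~\ref{thm:main} is due to Colliot-Th\'el\`ene and Sansuc for tori \cite[Prop.~7.4]{CTS}, and to Gille for isotropic, absolutely almost simple, simply connected groups \cite[Thms.~5.9 and~7.2]{Gi09}. The closest earlier work is that of Gille and Stavrova \cite{GS}, who treat these two classes over rings. In both classes $RG$ has explicit generators, namely the points of a quasi-trivial torus or of the root groups. No such description was available for anisotropic groups in general, and to our knowledge the problem was open for them. Retract rationality cannot be replaced by stable rationality in Theorem~\ref{thm:main}, since the two notions already differ for tori. The corresponding question for varieties other than groups is not addressed here.

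\medskip
\noindent{\sc Acknowledgement.}
Three earlier ideas are used. The modification of a torsor on $\PP^1_A$ along a divisor over which the group is isotropic, found by a Bertini argument, comes from Fedorov and Panin \cite{FP}. The passage from lifting to retract rationality is Saltman's \cite{Sa}. The use of a relative curve in \S\ref{sec:inj} is modelled on work on the Grothendieck--Serre conjecture, and appears for isotropic groups in \cite{GS}.

\section{Cocharacters of reductive groups}\label{sec:cochar}

\noindent
We use \cite{SGA3} as our reference for group schemes. A cocharacter of $G$ over a ring $C$ is a homomorphism $\lambda\colon\mathbb{G}_{m,C}\to G_C$. It determines opposite parabolic subgroups $P_{\pm\lambda}=U_{\pm\lambda}\rtimes Z_\lambda$, where $Z_\lambda$ is the centralizer of $\lambda$.

\begin{proposition}\label{prop:facts}
Let $G$ be a reductive group scheme over a noetherian ring $C$, let $I$ be an ideal of $C$, and let $\lambda$ be a cocharacter over $C$.
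\begin{enumerate}
\item If $C$ is $I$-adically complete, then every cocharacter over $C/I$ lifts to $C$, and any two lifts are conjugate under $G(C)$.
\item The scheme $U_\lambda$ is isomorphic to a vector bundle over $C$. In particular, $U_\lambda(C)\to U_\lambda(C/I)$ is surjective.
\item If $C$ is local, then $G(C)=U_\lambda(C)\,U_{-\lambda}(C)\,U_\lambda(C)\,Z_\lambda(C)$.
\end{enumerate}
\end{proposition}

\begin{proof}
See \cite[IX.7.1 and IX.7.3]{SGA3} for (i), \cite[XXVI.2.1 and XXVI.2.5]{SGA3} for (ii), and \cite[XXVI.5.2]{SGA3} for (iii).
\end{proof}

\begin{remark}\label{rem:line}
Let $A$ be local, let $\Omega$ be open in $\Aff^N_A$, and let $\phi\colon\Omega\to G$ be an $A$-morphism. Then $\phi(a)\phi(b)^{-1}\in RG(A)$ for all $a,b\in\Omega(A)$. Indeed, $ta+(1-t)b$ sends both closed points of the semilocal scheme $\Spec A[t]_\Sigma$ into $\Omega$, so it belongs to $\Omega(A[t]_\Sigma)$.
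\end{remark}

The next lemma is standard. We include a proof that works in all characteristics.

\begin{lemma}\label{lem:hensel}
Let $G$ be a reductive group scheme over a noetherian henselian local ring $A$ with residue field $K$. \textup{(}The case $A=K$ is allowed.\textup{)}
\begin{enumerate}
\item If $K$ is finite, then $G(A)=RG(A)$.
\item If $K$ is infinite, there are a smooth $A$-scheme $V$, a point $v_0\in V(A)$ and a morphism $\sigma\colon V\to G$ which is smooth along $v_0$ and satisfies $\sigma(V(A))\subset RG(A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $T$ be a maximal torus of $G$. If $K$ is finite, we choose $T$ in a Borel subgroup, as we may by Lang's theorem and Hensel's lemma. Let $A'$ be a finite \'etale cover of $A$ splitting $T$, let $T'$ be the Weil restriction of $T_{A'}$ to $A$, and let $\nu\colon T'\to T$ be the norm. Locally for the \'etale topology, $\nu$ is a product map $T^j\to T$. Hence it is smooth and surjective, and its kernel is a torus. Since $T'$ is open in an affine space, $\nu(T'(A))\subset RG(A)$ by Remark~\ref{rem:line}.

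If $K$ is finite, Lang's theorem and Hensel's lemma give $\nu(T'(A))=T(A)$. Now (i) follows from Proposition~\ref{prop:facts}(ii) and (iii), applied to the sum of the positive coroots.

If $K$ is infinite, choose $x_0\in T'(A)$ such that no root takes the value $1$ on the reduction $t_0$ of $\nu(x_0)$. Put $V=G\times T'$, $v_0=(1,x_0)$ and $\sigma(g,x)=g\nu(x)g^{-1}$. On the closed fiber, the differential of $\sigma$ at $v_0$ is surjective, because $1-\operatorname{Ad}(t_0)$ is invertible on each root space. Thus $\sigma$ is smooth along $v_0$. As $RG(A)$ is normal, it contains $\sigma(V(A))$.
\end{proof}

\begin{notation}\label{not:main}
From here until the proof of Theorem~\ref{thm:lift} is complete, $A$, $K$ and $G$ are as in that theorem, and a bar denotes reduction modulo the maximal ideal of $A$. Let $A'$ be a connected finite \'etale cover of $A$ that splits $G$. A faithful representation of the split group $G_{A'}$, viewed as a free $A$-module, gives a closed embedding $G\subset\GL_{n,A}$, which we fix. For a closed point $x$ of $\Aff^1_K$, we write $O_x$ for the completed local ring, $F_x$ for its fraction field and $K(x)$ for its residue field. The extension $K(x)/K$ may be inseparable.
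\end{notation}

\begin{definition}\label{def:cell}
For a cocharacter $\lambda$ of $G$ over $K(x)$, let
\[
C_x(\lambda)=G(O_x)\,\tilde\lambda(\pi)\,G(O_x)\subset G(F_x),
\]
where $\tilde\lambda$ is a lift of $\lambda$ to $O_x$ and $\pi$ is a uniformizer. By Proposition~\ref{prop:facts}(i), this set is independent of the choices. Since $G(O_x)\to G(K(x))$ is surjective, it depends only on the $G(K(x))$-conjugacy class of $\lambda$.
\end{definition}

\begin{proposition}\label{prop:cartan}
The group $G(F_x)$ is the union of the sets $C_x(\lambda)$.
\end{proposition}

\begin{proof}
This is the Cartan decomposition for the reductive $K$-group $G_K$ and the complete discrete valuation ring $O_x$; see \cite{AHH} and \cite[4.4.3]{BT}.
\end{proof}

Since $A$ is not assumed to be henselian, we cannot expect to lift the pair $(K(x),\lambda)$ to a finite flat $A$-algebra carrying a cocharacter. We now show that this becomes possible once an \'etale factor is added to $K(x)$.

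\begin{lemma}\label{lem:ci}
Let $X$ be a connected smooth projective $A$-scheme, let $x$ be a closed point of $\Aff^1_K$, and let $y\in X(K(x))$. Then there are a finite free $A$-algebra $B$, an isomorphism $B\otimes_AK\cong K(x)\times E'$ with $E'$ \'etale over $K$, and a point of $X(B)$ whose image in $X(K(x))$ is $y$.
\end{lemma}

\begin{proof}
Replacing $X$ by $X\times\PP^1_A$ and $y$ by $(y,x)$, we may assume that $y$ is a closed point of $X_K$ with residue field $K(x)$, and that $X$ has relative dimension $d\ge1$. Embed $X$ in a projective space over $A$. Let $M$ be the $K$-space of forms of degree $e$ that vanish at $y$. For large $e$, the linear system $M$ defines an immersion of $X_K\setminus\{y\}$, and $M$ maps onto the cotangent space $\mm_y/\mm_y^2$ of $X_K$ (after trivializing $\mathcal{O}(e)$ near $y$). This cotangent space has dimension $d$ over $K(x)$, since $X_K$ is regular.

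Consider two conditions on $(H_1,\dots,H_d)\in M^d$: that the zero scheme of the $H_i$ in $X_K\setminus\{y\}$ be \'etale over $K$ (possibly empty), and that their images form a $K(x)$-basis of $\mm_y/\mm_y^2$. The first holds on a dense open subset of $M^d$ by Bertini's theorem \cite[Cor.~6.11]{J}. The second is the nonvanishing of a determinant which is not identically zero. Since $K$ is infinite, we can satisfy both. The zero scheme of the $H_i$ in $X_K$ is then $\Spec(K(x)\times E')$ with $E'$ \'etale.

Lift the $H_i$ to forms over $A$, and let $Z\subset X$ be the zero scheme of the lifts. It is proper over the local ring $A$ and has finite closed fiber, so it is finite. It is flat, because the $H_i$ form a regular sequence on $X_K$ at each point of $Z_K$. We take $B=\mathcal{O}(Z)$.
\end{proof}

\begin{proposition}\label{prop:cochar}
Let $x$ be a closed point of $\Aff^1_K$, and let $\lambda_x$ be a cocharacter of $G$ over $K(x)$. Then there are a finite free $A$-algebra $B$, an isomorphism $B\otimes_AK\cong K(x)\times E'$ with $E'$ \'etale over $K$, and a cocharacter of $G$ over $B$ whose image over $K(x)$ is $G(K(x))$-conjugate to $\lambda_x$.
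\end{proposition}

\begin{proof}
The scheme $\Par(G)$ of parabolic subgroups is smooth and projective over $A$ \cite[XXVI.3.5]{SGA3}. Let $X$ be the scheme of pairs $(P,\nu)$, where $P$ is a parabolic subgroup with unipotent radical $U$ and $\nu$ is a central cocharacter of $P/U$. Thus $X$ is the scheme of cocharacters of a torus over $\Par(G)$, namely the radical of the universal $P/U$. Since $P$ acts trivially on the center of $P/U$, this torus is split over each component of $\Par(G)_{A'}$. The connected components of $X$ are therefore finite \'etale over $\Par(G)$, and hence smooth and projective over $A$.

The cocharacter $\lambda_x$ defines a point $(P_{\lambda_x},\lambda_x\bmod U_{\lambda_x})$ of $X(K(x))$. Apply Lemma~\ref{lem:ci} to the component containing it. We obtain an algebra $B$ and a pair $(P,\nu)$ over $B$ that induces this point. Choose a Levi subgroup of $P$ \cite[XXVI.2.3]{SGA3}, and regard $\nu$ as a cocharacter of it. Its image over $K(x)$ is conjugate to $\lambda_x$, because any two Levi subgroups of $P_{\lambda_x}$ are conjugate under $U_{\lambda_x}(K(x))$ \cite[XXVI.1.8]{SGA3}.
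\end{proof}

\section{Rational curves and proofs of Theorems~\ref{thm:lift} and~\ref{thm:main}}\label{sec:curves}

\noindent
We first show that a rational curve in $G_K$ lifts to $A$ as soon as its polar parts do. We then lift the polar parts of curves of the form $f(t)f(t+s)^{-1}$. The two theorems follow at the end of the section.

\begin{notation}\label{not:r}
For a monic polynomial $r\in A[t]$, let $W_r\subset\PP^1_A$ be the complement of the finite $A$-scheme defined by $r=0$, and let $\Lambda_r$ be the $r$-adic completion of $A[t]$. Thus $W_r$ contains the section $\infty$, and
\[
\Lambda_r\otimes_AK=\prod_zO_z,
\]
where $z$ runs over the closed points of $\Aff^1_K$ at which $\bar r$ vanishes. For $\gamma\in G(\Lambda_r[1/r])$, we denote by $\gamma_z$ its image in $G(F_z)$.
\end{notation}

\begin{lemma}\label{lem:glue}
Let $h\in G((W_r)_K)$ satisfy $h(\infty)=1$. Suppose there is an element $\gamma\in G(\Lambda_r[1/r])$ such that $h\in\gamma_zG(O_z)$ for every zero $z$ of $\bar r$. Then there exists $\phi\in G(W_r)$ with $\phi(\infty)=1$ and $\bar\phi=h$.
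\end{lemma}

\begin{proof}
By formal gluing \cite{BL}, there is a vector bundle $\mathcal{V}$ on $\PP^1_A$ which equals $\mathcal{O}^n$ on $W_r$ and whose completion along $r=0$ is $\gamma\Lambda_r^n\subset\Lambda_r[1/r]^n$. By hypothesis, the columns of $h$ form a basis of $\mathcal{V}_K$. In particular $H^1(\PP^1_K,\mathcal{V}_K)=0$, so these columns lift to global sections of $\mathcal{V}$ by cohomology and base change. The locus where the lifts fail to be a basis is closed and misses the closed fiber, so it is empty. The lifts therefore form a matrix $\phi\in\GL_n(W_r)$ such that $\bar\phi=h$ and
\[
\psi:=\gamma^{-1}\phi\in\GL_n(\Lambda_r).
\]
Replacing $\phi$ by $\phi\cdot\phi(\infty)^{-1}$, we may also assume that $\phi(\infty)=1$.

As $G$ is reductive, the quotient $G\backslash\GL_n$ is an affine $A$-scheme \cite[9.4.1 and 9.7.5]{Al}. Let $\theta$ be the quotient map. The points $\theta(\phi)$ and $\theta(\psi)$ agree over $\Lambda_r[1/r]$, and
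\[
\mathcal{O}(W_r)\times_{\Lambda_r[1/r]}\Lambda_r=H^0(\PP^1_A,\mathcal{O})=A.
\]
Hence $\theta(\phi)$ is constant. Its value at $\infty$ is $\theta(1)$, so $\phi$ takes its values in $G$.
\end{proof}

\begin{proposition}\label{prop:pairs}
Let $f\in G(K(t))$ be defined at $\infty$. Let $m\in K[t]$ be the product of the distinct monic irreducible polynomials at whose zeros $f$ is not defined. Suppose that $s\in K$ is such that $m(t)$ and $m(t+s)$ are coprime and $m(0)m(s)\ne0$. Then $f(0)f(s)^{-1}$ is the reduction of an element of $RG(A)$.
\end{proposition}

\begin{proof}
If $m=1$, then $f$ is constant and there is nothing to prove. We therefore assume that $m\neq1$, which forces $s\ne0$. Put
\[
h(t)=f(t)f(t+s)^{-1},
\]
so that $h(\infty)=1$ and $h(0)=f(0)f(s)^{-1}$.

\smallskip
\emph{Step 1: the poles of $h$.}
Let $E=K[t]/(m)=\prod_xK(x)$, where $x$ runs over the zeros of $m$, and let $\tau\in E$ be the class of $t$. For each such $x$, let $x'$ be the corresponding zero of $m(t+s)$. The substitution $t\mapsto t+s$ gives an isomorphism $O_x\to O_{x'}$. We use it to identify $K(x')$ with $K(x)$. The class of $t$ in $K(x')$ then becomes the $x$-component of $\tau-s$.

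By Proposition~\ref{prop:cartan}, we have $f\in C_x(\lambda_x)$ for some cocharacter $\lambda_x$ over $K(x)$. The coprimality assumption says that $f(t+s)$ is defined at $x$ and that $f(t)$ is defined at $x'$. Hence
\begin{equation}\label{eq:types}
h\in C_x(\lambda_x)\qquad\text{and}\qquad h\in C_{x'}(-\lambda_x).
\end{equation}
At all other points of $\PP^1_K$, the map $h$ is defined.

\smallskip
\emph{Step 2: a divisor over $A$.}
Apply Proposition~\ref{prop:cochar} to each $\lambda_x$, and let $B=\prod_xB_x$ be the product of the resulting algebras. Then $B$ is finite and free over $A$, and $B\otimes_AK=E\times E'$ with $E'$ \'etale. There is a cocharacter $\lambda$ over $B$ whose image over each $K(x)$ is conjugate to $\lambda_x$.

Since $K$ is infinite, $E'=K[\epsilon]$ for some $\epsilon$. The characteristic polynomial $\ell$ of $\epsilon$ is separable. After adding a suitable element of $K$ to $\epsilon$, we may assume that $\ell$ is coprime to $t\,m(t)\,m(t+s)$. Choose $\alpha,\beta\in B$ with
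\[
\bar\alpha=(\tau,\epsilon)\qquad\text{and}\qquad\bar\beta=(\tau-s,\epsilon),
\]
and let $p_\alpha,p_\beta\in A[t]$ be their characteristic polynomials. Then
\begin{equation}\label{eq:charpoly}
\bar p_\alpha=m(t)\ell(t)\qquad\text{and}\qquad\bar p_\beta=m(t+s)\ell(t).
\end{equation}
Put $r=p_\alpha p_\beta$. Note that $r(0)\in A^\times$.

\smallskip
\emph{Step 3: a cocharacter along the divisor.}
By the Cayley--Hamilton theorem, $t-\alpha$ divides $p_\alpha$ and $t-\beta$ divides $p_\beta$ in $B[t]$. So there is a natural homomorphism
\begin{equation}\label{eq:iso}
A[t]/(r)\longrightarrow B[t]\big/\bigl((t-\alpha)(t-\beta)\bigr).
\end{equation}
We claim that it is an isomorphism. Both sides are free $A$-modules of the same rank, so it suffices to prove surjectivity over $K$. By \eqref{eq:charpoly} and the Chinese remainder theorem, the reduction of \eqref{eq:iso} is the product of the three maps
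\[
K[t]/(m(t))\to E,\qquad K[t]/(m(t+s))\to E,\qquad
K[t]/(\ell^2)\to E'[t]/(t-\epsilon)^2 .
\]
The first two send $t$ to $\tau$ and to $\tau-s$, and they are isomorphisms. The third is surjective modulo $t-\epsilon$. It sends $\ell$ to $\frac{d\ell}{dt}(\epsilon)\,(t-\epsilon)$, and $\frac{d\ell}{dt}(\epsilon)$ is a unit because $\ell$ is separable. Hence the third map is surjective too, and the claim holds.

Thus $\Lambda_r/r\Lambda_r=A[t]/(r)$ is a $B$-algebra. With the identifications of Step~1, the induced maps $B\to K(x)$ and $B\to K(x')$ both equal the projection of $B$ onto the factor $K(x)$ of $E$. By Proposition~\ref{prop:facts}(i), the image of $\lambda$ over $\Lambda_r/r\Lambda_r$ lifts to a cocharacter $\mu$ over $\Lambda_r$. Its images over $K(x)$ and over $K(x')$ are both conjugate to $\lambda_x$.

\smallskip
\emph{Step 4: the polar parts.}
The factor $\ell$ cancels in the quotient
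\[
u=\bar p_\alpha/\bar p_\beta=m(t)/m(t+s).
\]
So $u$ has valuation $1$ at each $x$, valuation $-1$ at each $x'$, and valuation $0$ at the zeros of $\ell$. At the zeros of $\ell$ the map $h$ is defined. Together with \eqref{eq:types}, this shows that
\[
h\in G(O_z)\,\mu(u)\,G(O_z)\qquad\text{for every zero $z$ of $\bar r$.}
\]
Apply Proposition~\ref{prop:facts}(iii) to the left-hand factor. Since $Z_\mu(O_z)$ commutes with $\mu(u)$, we find
\[
h\in e_z\,\mu(u)\,G(O_z)\qquad\text{with}\quad e_z\in U_\mu(O_z)\,U_{-\mu}(O_z)\,U_\mu(O_z).
\]
The ring $\prod_zO_z$ is a quotient of $\Lambda_r$. By Proposition~\ref{prop:facts}(ii), the family $(e_z)$ therefore lifts to an element $e\in G(\Lambda_r)$. Then
\[
\gamma=e\,\mu(p_\alpha/p_\beta)\in G(\Lambda_r[1/r])
\]
satisfies the hypothesis of Lemma~\ref{lem:glue}.

We obtain $\phi\in G(W_r)$ with $\phi(\infty)=1$ and $\bar\phi=h$. Since $r(0)$ is a unit, $W_r$ contains the section $0$. Hence $\phi((1-t)/t)$ is an element of $G(A[t]_\Sigma)$ with values $1$ at $t=0$ and $\phi(0)$ at $t=1$. So $\phi(0)$ lies in $RG(A)$, and its reduction is $h(0)$.
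\end{proof}

\begin{remark}
The construction generalizes the norms that occur in \cite{PTW}. Let $\chi\colon G\to\Gm$ be a character, and put $n_x=\langle\chi,\lambda_x\rangle$. Comparing divisors on $\PP^1_A$, we get
\[
\chi(\phi(0))=\prod_xN_{B_x/A}(\alpha/\beta)^{n_x}.
\]
If $G$ is the group of proper similitudes of a quadratic form and $\chi$ is the multiplier, then the form is hyperbolic over $B_x$ whenever $n_x$ is odd.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:lift}]
Let $g\in RG(K)$. Since $K$ is infinite, a change of coordinate on $\PP^1_K$ allows us to write $g=f(a)f(b)^{-1}$, where $a,b\in K$ and $f\in G(K(t))$ is defined at $a$, $b$ and $\infty$. Apply Proposition~\ref{prop:pairs} to $f(t+a)$. Its hypotheses exclude only finitely many $s$, so $f(a)f(c)^{-1}$ lifts to $RG(A)$ for all but finitely many $c\in K$. The same holds with $b$ in place of $a$. Choosing $c$ suitable for both, we see that
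\[
g=\bigl(f(a)f(c)^{-1}\bigr)\bigl(f(b)f(c)^{-1}\bigr)^{-1}
\]
lifts to $RG(A)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The implication (i)~$\Rightarrow$~(ii) is well known, and we recall the argument. Let $U$ be a dense open subset of $G$ which is a retract of an open subset of an affine space. If $E$ is infinite, then $G(E)$ is Zariski dense in $G_E$ \cite[18.3]{Bo}, so $G(E)=U(E)U(E)^{-1}$. This set lies in $RG(E)$ by Remark~\ref{rem:line}. If $E$ is finite, we use Lemma~\ref{lem:hensel}(i). Clearly (ii) implies (iii).

Assume (iii). We may suppose that $\dim G>0$, so that $k(G)$ is infinite even if $k$ is finite. Embed $G$ as a closed subvariety of $\Aff^N_k$, and let $A$ be the local ring of $\Aff^N_k$ at the generic point $\xi$ of $G$. Its residue field is $k(G)$. By Theorem~\ref{thm:lift}, the point $\xi\in RG(k(G))$ lifts to $G(A)$. The lift extends to a morphism $\rho\colon\Omega\to G$ on an open neighborhood $\Omega$ of $\xi$ in $\Aff^N_k$. Put $U=\Omega\cap G$. The restriction of $\rho$ to $U$ agrees with the inclusion at the generic point, and hence everywhere. Thus $\rho\colon\rho^{-1}(U)\to U$ is a retraction, and (i) holds.
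\end{proof}

For a quadratic form $q$, let $G(q)$ denote the group of multipliers of its similitudes. The criterion for $R$-triviality used in \cite{PTW} now becomes a criterion for retract rationality.

\begin{corollary}
Let $q$ be a nondegenerate quadratic form of even dimension over a field $k$ of characteristic different from $2$. Then $\PGO_+(q)$ is retract rational if and only if $G(q_E)=\Hyp(q_E)$ for every field extension $E/k$.
\end{corollary}

\begin{proof}
By \cite[Thm.~1]{Me}, $\PGO_+(q)(E)/R\cong G(q_E)/\Hyp(q_E)$.
\end{proof}

In the same way, all the adjoint groups shown to be $R$-trivial by Archita and Becher in \cite{AB1} and \cite{AB2} are retract rational.

\section{Weak approximation and specialization}\label{sec:appl}

\noindent
Theorem~\ref{thm:lift} also gives information about groups that are not $R$-trivial. It shows that the $R$-trivial points over all extensions of $k$ come from rational varieties defined over $k$ itself.

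\begin{proposition}\label{prop:param}
Let $G$ be a reductive group over an infinite field $k$, let $E/k$ be a field extension, and let $g\in RG(E)$. Then there are a principal open subset $\Omega$ of an affine space over $k$, a $k$-morphism $\phi\colon\Omega\to G$, and points $a_0\in\Omega(k)$ and $a\in\Omega(E)$ such that $\phi(a_0)=1$ and $\phi(a)=g$.
\end{proposition}

\begin{proof}
We may assume that $E$ is finitely generated over $k$. Then $E$ is the residue field of the local ring $A$ of some affine space $\Aff^M_k$ at some point $\xi$. By Theorem~\ref{thm:lift}, there exists $f\in G(A[t]_\Sigma)$ such that $f(0)=1$ and $f(1)$ reduces to $g$. The ring $A[t]_\Sigma$ is a localization of the coordinate ring of $\Aff^M_k\times\Aff^1_k$. So $f$ extends to a morphism $\phi\colon\Omega\to G$ on a principal open set containing $(\xi,0)$ and $(\xi,1)$. We take $a=(\xi,1)$. The set $\Omega\cap(\Aff^M_k\times\{0\})$ is nonempty, and $\phi$ is identically $1$ on it. We take for $a_0$ any of its $k$-points.
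\end{proof}

\begin{theorem}\label{thm:wa}
Let $G$ be a reductive group over a field $k$, and let $k_1,\dots,k_j$ be the completions of $k$ at pairwise inequivalent nontrivial absolute values. Then the closure of $RG(k)$ in $\prod_iG(k_i)$ is $\prod_iRG(k_i)$, and the closure of $G(k)$ is $G(k)\cdot\prod_iRG(k_i)$. In particular, $G(k)$ is dense in $\prod_iG(k_i)$ if and only if
\[
G(k)/R\longrightarrow\prod_iG(k_i)/R
\]
is surjective.
\end{theorem}

\begin{proof}
Let $g\in RG(k_1)$, and take $\Omega$, $\phi$, $a_0$ and $a$ as in Proposition~\ref{prop:param}. By weak approximation for $k$, the point $(a,a_0,\dots,a_0)$ lies in the closure of $\Omega(k)$. By Remark~\ref{rem:line}, $\phi(\Omega(k))\subset RG(k)$. Hence $(g,1,\dots,1)$ lies in the closure of $RG(k)$. The same argument applies to each factor. Since the closure is a subgroup, it contains $\prod_iRG(k_i)$.

By Lemma~\ref{lem:hensel}(ii) and the implicit function theorem, each $RG(k_i)$ has nonempty interior. So $\prod_iRG(k_i)$ and $G(k)\cdot\prod_iRG(k_i)$ are open subgroups, and hence closed. The assertions follow.
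\end{proof}

\begin{remark}
Let $F_1,F_2\subset F_0$ be the patching fields of \cite[\S3]{GP}, so that $F_0$ is the completion of $F_1$. In \cite[Prop.~3.7(2)]{GP}, Gille and Parimala prove that $RG(F_0)=RG(F_1)RG(F_2)$ provided $RG(F_1)$ is dense in $RG(F_0)$. By Theorem~\ref{thm:wa}, this proviso is always satisfied.
\end{remark}

The next statement is proved in \cite{GS} when $A$ is regular and contains a field, and for general $A$ when $G$ is a torus or is isotropic and simply connected.

\begin{theorem}\label{thm:rigid}
Let $A$ be a noetherian henselian local ring with residue field $K$, and let $G$ be a reductive group scheme over $A$. Then $G(A)/R\to G(K)/R$ is an isomorphism.
\end{theorem}

\begin{proof}
The map is surjective by Hensel's lemma. If $K$ is finite, its source is trivial by Lemma~\ref{lem:hensel}(i). Suppose that $K$ is infinite, and let $V$, $v_0$ and $\sigma$ be as in Lemma~\ref{lem:hensel}(ii). Let $g\in G(A)$ have $R$-trivial reduction. By Theorem~\ref{thm:lift}, after multiplying $g$ by an element of $RG(A)$ we may assume that $g$ and $\sigma(v_0)$ have the same reduction. Since $\sigma$ is smooth along $v_0$, Hensel's lemma gives $v\in V(A)$ with $g=\sigma(v)$. Hence $g\in RG(A)$.
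\end{proof}

For the following corollary we use the specialization theorem for $R$-equivalence. It says that if $G$ is a reductive group scheme over a complete discrete valuation ring $O$ with fraction field $F$, then every element of $G(O)\cap RG(F)$ has $R$-trivial reduction. See \cite{Gi04} for residue characteristic different from $2$, and the appendix of \cite{CHHKPS} in general. For tori and isotropic simply connected groups over a smooth variety, the corollary is in \cite{GS}.

\begin{corollary}
Let $G$ be a reductive group scheme over a connected regular noetherian scheme. If the generic fiber of $G$ is retract rational, then so is every fiber.
\end{corollary}

\begin{proof}
Using a regular system of parameters and induction, we reduce to the case where the base is a discrete valuation ring, with fraction field $F$ and residue field $k$. Let $O'$ be the completed local ring of $G$ at the generic point of $G_k$. It is a complete discrete valuation ring with residue field $k(G_k)$, and its fraction field $F'$ contains $F$. The tautological point of $G(O')$ lies in $RG(F')$, because $G_F$ is $R$-trivial. Its reduction is the generic point of $G_k$, which is therefore $R$-trivial. Now apply Theorem~\ref{thm:main}.
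\end{proof}

\section{Theorem~\ref{thm:lift} and smooth varieties}\label{sec:inj}

\noindent
We conclude with an analogue, for $R$-equivalence, of the Grothendieck--Serre injectivity property. It is proved in \cite{GS} for tori and isotropic simply connected groups, which there need not be constant. We assume that the group is defined over the ground field, but put no further condition on it.

\begin{theorem}\label{thm:inj}
Let $G$ be a reductive group over an infinite field $k$. Let $B$ be the local ring of a smooth irreducible $k$-variety $Y$ at a point $y$, and let $F=k(Y)$. Then $G(B)/R\to G(F)/R$ is injective.
\end{theorem}

\begin{proof}
Let $g\in G(B)\cap RG(F)$, and take $\Omega\subset\Aff^N_k$, $\phi$, $a_0$ and $a\in\Omega(F)$ as in Proposition~\ref{prop:param}. By Remark~\ref{rem:line},
\begin{equation}\label{eq:omega}
\phi(\Omega(B))\subset RG(B).
\end{equation}
We may therefore assume that the rational map $a\colon Y\dashrightarrow\Omega$ is not defined at $y$. After shrinking $Y$, we may assume that $Y$ is affine, that $g\in G(Y)$, and that $a$ is defined outside a reduced principal divisor $Z$ through $y$.

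By Gabber's presentation lemma \cite[Thm.~3.1.1]{CHK}, after a further shrinking of $Y$ around $y$ there are an open subset $V$ of an affine space and an \'etale morphism $Y\to\Aff^1_V$ such that $Z$ is finite over $V$ and $Z\to\Aff^1_V$ is a closed immersion. Put $C=Y\times_V\Spec B$ and $Z_B=Z\times_V\Spec B$. The morphism $C\to\Aff^1_B$ is \'etale, and $C$ has a diagonal section $\Delta$ over $B$. Choose the coordinate $t$ on $\Aff^1_B$ so that $\Delta$ lies over $t=0$. Let $\mm$ be the maximal ideal of $B$, let $S_0$ be the local ring of $\Aff^1_B$ at $(\mm,t)$, and let $S$ be the local ring of $C$ at the closed point of $\Delta$. Then $S_0\to S$ is faithfully flat and essentially \'etale.

Both $\Delta$ and $Z_B$ map isomorphically onto closed subschemes of $\Aff^1_B$. As $C\to\Aff^1_B$ is \'etale, each of them is open in the preimage of its image. It follows that $S/tS=S_0/tS_0=B$. It also follows that the ideal $I$ of $Z_B$ in $S_0$ generates the ideal of $Z_B$ in $S$, and that $S/IS=S_0/I$. Since $IS$ is principal, so is $I$, say $I=zS_0$. Put $w=tz$. From $S=S_0+tS=S_0+zS$ we get
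\begin{equation}\label{eq:dense}
S=S_0+w^MS\qquad\text{for all $M\geq1$.}
\end{equation}
Moreover $w\notin\mm S_0$, because $Z_B$ is finite over $B$.

Pulling back along $C\to Y$, we obtain $a\in\Omega(S[1/w])$ such that $\phi(a)\in G(S)$ and $\phi(a)$ reduces to $g$ modulo $t$. Give $S[1/w]$ the topology in which the sets $w^MS$ are a basis of neighborhoods of $0$. Since $w$ lies in the maximal ideal of $S$, the units form an open set and inversion is continuous. So $\Omega(S[1/w])$ is open in $S[1/w]^N$, and $\phi$ is continuous on it. Fix affine coordinates on $G$. By \eqref{eq:dense}, there is a point $a'\in S_0[1/w]^N$ which lies in $\Omega(S[1/w])$ and is such that the coordinates of $\phi(a')$ and $\phi(a)$ are congruent modulo $wS$.

By faithful flatness, $a'\in\Omega(S_0[1/w])$, and the coordinates of $\phi(a')$ lie in $S\cap S_0[1/w]=S_0$. Thus the rational map $\phi(a')\colon\Aff^1_B\dashrightarrow G$ is defined along $t=0$, and its value there is $g$. On the other hand, $w\notin\mm S_0$, so the rational map $a'\colon\Aff^1_B\dashrightarrow\Omega$ is defined at the generic point of the closed fiber. Since $k$ is infinite, $a'$ is defined along $t=c$ for some $c\in k^\times$. Hence $g$ and $\phi(a'(c))$ have the same class in $G(B)/R$. This class is trivial by \eqref{eq:omega}.
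\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} J. Alper, \emph{Adequate moduli spaces and geometrically reductive group schemes}, Algebr. Geom. \textbf{1} (2014), 489--531.

\bibitem{AHH} J. Alper, D. Halpern-Leistner and J. Heinloth, \emph{Cartan--Iwahori--Matsumoto decompositions for reductive groups}, Pure Appl. Math. Q. \textbf{17} (2021), 593--604.

\bibitem{AB1} M. Archita and K. J. Becher, \emph{$R$-triviality for groups of proper projective similitudes}, arXiv:2506.21717.

\bibitem{AB2} M. Archita and K. J. Becher, \emph{Totally decomposable algebras with involution and $R$-triviality}, arXiv:2602.10302.

\bibitem{BL} A. Beauville and Y. Laszlo, \emph{Un lemme de descente}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{320} (1995), 335--340.

\bibitem{Bo} A. Borel, \emph{Linear Algebraic Groups}, 2nd ed., Springer, 1991.

\bibitem{BT} F. Bruhat and J. Tits, \emph{Groupes r\'eductifs sur un corps local, I}, Publ. Math. IH\'ES \textbf{41} (1972), 5--251.

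\bibitem{CHHKPS} J.-L. Colliot-Th\'el\`ene, D. Harbater, J. Hartmann, D. Krashen, R. Parimala and V. Suresh, \emph{Local-global principles for constant reductive groups over semi-global fields}, Michigan Math. J. \textbf{72} (2022); arXiv:2108.12349.

\bibitem{CHK} J.-L. Colliot-Th\'el\`ene, R. T. Hoobler and B. Kahn, \emph{The Bloch--Ogus--Gabber theorem}, Fields Inst. Commun. \textbf{16} (1997), 31--94.

\bibitem{CTS} J.-L. Colliot-Th\'el\`ene and J.-J. Sansuc, \emph{Principal homogeneous spaces under flasque tori: applications}, J. Algebra \textbf{106} (1987), 148--205.

\bibitem{SGA3} M. Demazure and A. Grothendieck, \emph{Sch\'emas en groupes (SGA 3)}, Lecture Notes in Math. 151--153, Springer, 1970.

\bibitem{FP} R. Fedorov and I. Panin, \emph{A proof of the Grothendieck--Serre conjecture on principal bundles over regular local rings containing infinite fields}, Publ. Math. IH\'ES \textbf{122} (2015), 169--193.

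\bibitem{Gi04} P. Gille, \emph{Sp\'ecialisation de la $R$-\'equivalence pour les groupes r\'eductifs}, Trans. Amer. Math. Soc. \textbf{356} (2004), 4465--4474.

\bibitem{Gi09} P. Gille, \emph{Le probl\`eme de Kneser--Tits}, S\'eminaire Bourbaki, Exp.~983, Ast\'erisque \textbf{326} (2009), 39--81.

\bibitem{GP} P. Gille and R. Parimala, \emph{A local-global principle for twisted flag varieties}, arXiv:2301.07572.

\bibitem{GS} P. Gille and A. Stavrova, \emph{$R$-equivalence on reductive group schemes}, arXiv:2107.01950.

\bibitem{J} J.-P. Jouanolou, \emph{Th\'eor\`emes de Bertini et applications}, Progr. Math. 42, Birkh\"auser, 1983.

\bibitem{Me} A. S. Merkurjev, \emph{$R$-equivalence and rationality problem for semisimple adjoint classical algebraic groups}, Publ. Math. IH\'ES \textbf{84} (1996), 189--213.

\bibitem{PTW} R. Parimala, J.-P. Tignol and R. M. Weiss, \emph{The Kneser--Tits conjecture for groups with Tits-index $E_{8,2}^{66}$ over an arbitrary field}, Transform. Groups \textbf{17} (2012), 209--231; arXiv:1008.1868.

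\bibitem{Sa} D. J. Saltman, \emph{Retract rational fields and cyclic Galois extensions}, Israel J. Math. \textbf{47} (1984), 165--215.

\end{thebibliography}

\end{document}
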